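\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\av}[1]{\Big\langle\!\!\Big\langle #1 \Big\rangle\!\!\Big\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cpc}{cap}
\allowdisplaybreaks

\begin{document}

\title[The additivity principle in strong and in weak contact]
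{The additivity principle for boundary driven diffusive systems in strong and in weak contact with reservoirs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the current of one-dimensional symmetric exclusion processes with speed change, gradient or not, coupled to two reservoirs. When the contact is strong, we prove the additivity principle of Bodineau and Derrida: the long-time cumulant generating function converges to a variational problem over time-independent profiles. The macroscopic part of the proof applies to arbitrary transport coefficients, in every dimension. When the contact is weak, so that the boundary conditions are of Robin type, we show that the principle can fail.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Out of equilibrium, the large deviations of the density and of the current take the place of the thermodynamic potentials. The macroscopic fluctuation theory \cite{MFT} derives both from a dynamical large deviations principle. Such principles go back to \cite{KOV}. They were obtained for the exclusion process in strong contact with reservoirs in \cite{B03}, and in weak contact by Franco, Gon\c calves, Landim and Neumann \cite{FGLN}; see also \cite{BL}. They lead to an optimization over space-time trajectories, which still has to be solved.

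In 2004, Bodineau and Derrida \cite{BD04} proposed a solution for the current of any one-dimensional system with diffusivity $D$ and mobility $\sigma$. According to their \emph{additivity principle}, the cost per unit time of sustaining a current $J$ between reservoirs at densities $\alpha$ and $\beta$ is
\begin{equation*}
U(J)\;=\;\inf_{\rho(0)=\alpha,\ \rho(1)=\beta}\ \int_0^1\frac{[J+D(\rho)\,\rho']^2}{4\,\sigma(\rho)}\,dx\;.
\end{equation*}
This formula determines all cumulants of the current. For the simple exclusion process it agrees with the one of Derrida, Dou\c cot and Roche \cite{DDR}.

Soon afterwards, Bertini, De Sole, Gabrielli, Jona-Lasinio and Landim \cite{B06,B07} showed that the principle amounts to the time-independence of the optimal trajectory. They proved this by convexity when $D\sigma''\le D'\sigma'$, a condition which covers the simple exclusion and zero-range processes. They also showed, as did \cite{BD05}, that on a ring travelling waves may be cheaper than stationary profiles. The exchange of the long-time and hydrodynamic limits was justified in \cite{BGL} for the weakly asymmetric exclusion process on the torus.

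For open systems with general coefficients the principle has, to our knowledge, remained a conjecture; see \cite{H25,JD26} for recent accounts. It was tested numerically in \cite{HG}. A criterion for stability under small time-dependent perturbations was proposed in \cite{SA}, and \cite{SDA} reported numerical evidence of a transition to time-dependent profiles. Baek, Kafri and Lecomte \cite{BKL} found phase transitions between stationary profiles, and observed that $U$ is not convex when these are of first order; see also \cite{S17}. Working with time-independent profiles, \cite{ABDS} extended the formula to higher-dimensional domains, and \cite{DHS,SS} to the simple exclusion process in weak contact with reservoirs.

In this article, we prove the additivity principle in strong contact with no convexity assumption. The true rate function is convex, so the principle can hold in general only for the convex envelope of $U$, or equivalently for the cumulant generating function, and we prove it in this form. We do so first for the macroscopic problem, with arbitrary $D$ and $\sigma$ and in any dimension, and then for one-dimensional exclusion processes with speed change, without the gradient condition. We also show that the strength of the contact is essential. With the reservoirs of \cite{FGLN} and a suitable gradient dynamics in the bulk, a time-periodic trajectory is strictly cheaper than any mixture of stationary ones.

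The main observation is that the Bodineau--Derrida formula can be inverted in terms of the distance on a Riemannian surface built from the mobility. The distance function then provides a subsolution of the infinite-dimensional Hamilton--Jacobi equation, and so bounds the cost of all trajectories at once. The use of distances as subsolutions is classical in finite dimensions \cite{FS}. To reach the particle system we combine the minimax formula for the principal eigenvalue \cite{DV} with the correctors of Varadhan's nongradient method \cite{V93,FUY}. Neither a hydrodynamic limit nor a dynamical large deviations principle is needed.

\section{Notation and Results}

\subsection*{The model}

Fix $0<\alpha,\beta<1$, $A,B>0$ and $0\le\theta\le1$. Let $c$ be a strictly positive cylinder function on $\{0,1\}^{\bb Z}$ which does not depend on $\eta_0$, $\eta_1$. Write $(\tau_if)(\eta)=f(\eta_{\,\cdot+i})$ and $c_i=\tau_ic$. The state space is $\Omega_N=\{0,1\}^{\{0,\dots,N\}}$, and cylinder functions are evaluated on it by leaving the other sites empty. Denote by $\eta^{i,k}$ the configuration $\eta$ with the variables at $i$ and $k$ exchanged, and by $\eta^i$ the one with the variable at $i$ flipped. Let $(\nabla_if)(\eta)=f(\eta^{i,i+1})-f(\eta)$. The generator is
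\begin{align*}
(L_Nf)(\eta)\;=\;\sum_{i=0}^{N-1}c_i(\eta)\,(\nabla_if)(\eta)
&\;+\;\frac{\alpha(1-\eta_0)+(1-\alpha)\eta_0}{A\,N^\theta}\,[f(\eta^0)-f(\eta)]\\
&\;+\;\frac{\beta(1-\eta_N)+(1-\beta)\eta_N}{B\,N^\theta}\,[f(\eta^N)-f(\eta)]\;.
\end{align*}
The contact is \emph{strong} if $\theta<1$ and \emph{weak} if $\theta=1$. Up to the time scale and the labelling of the sites, the model of \cite{FGLN} is the case $c\equiv1$, $\theta=1$.

\subsection*{The current}

Let $Q_t$ be the number of particles created minus the number removed at site $0$ up to time $t$, and set
\begin{equation*}
\Lambda_N(\lambda)\;=\;\lim_{t\to\infty}\frac Nt\,\log\bb E_\eta\big[e^{\lambda Q_t}\big]\;,\qquad I_N\;=\;\Lambda_N^*\;.
\end{equation*}
A star denotes the Legendre transform. By the Perron--Frobenius theorem, the limit exists, does not depend on $\eta$ and is analytic in $\lambda$. By the G\"artner--Ellis theorem, $NQ_t/t$ satisfies, as $t\to\infty$, a large deviations principle with speed $t/N$ and rate function $I_N$.

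\subsection*{The transport coefficients}

Denote by $\nu_r[\,\cdot\,]$ the expectation under the Bernoulli product measure of density $r$, and let $\chi(r)=r(1-r)$. Put $w=\eta_0-\eta_1$ and, for a cylinder function $f$, $\xi_f=\sum_{i\in\bb Z}\nabla_0\tau_if$. The mobility and the diffusivity are given by the usual variational formula \cite{Sp}:
\begin{equation}\label{sigma}
\sigma(r)\;=\;\frac12\,\inf_f\,\nu_r\big[c\,(w+\xi_f)^2\big]\;,\qquad D(r)\;=\;\frac{\sigma(r)}{\chi(r)}\;.
\end{equation}
Both are continuous and positive on $(0,1)$; see Appendix \ref{app}. The rate $c$ is \emph{gradient} if $cw=g-\tau_1g$ for some cylinder function $g$. We do not assume this.

\subsection*{The rate functional}

A \emph{path} is a pair $(\rho,j)$ of $C^1$ functions on $\bb R\times[0,1]$, periodic in time with a common period, such that $0<\rho<1$ and $\partial_t\rho+\partial_xj=0$. Double brackets denote the average over a period, and the time variable is omitted inside them. The average $\bar\jmath$ of $j(\cdot,x)$ does not depend on $x$. Let
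\begin{equation*}
\mc I^{\rm bulk}(\rho,j)\;=\;\av{\int_0^1\frac{[j+D(\rho)\,\partial_x\rho]^2}{4\,\sigma(\rho)}\,dx}\;.
\end{equation*}
The cost of a path in strong contact, $\mc I^{\rm D}$, equals $\mc I^{\rm bulk}$ if $\rho(\cdot,0)\equiv\alpha$, $\rho(\cdot,1)\equiv\beta$, and $+\infty$ otherwise. In weak contact the cost involves the boundary Hamiltonian of \cite{FGLN},
\begin{equation*}
\mf b_{\alpha,A}(r,M)\;=\;\frac1A\Big\{(1-r)\,\alpha\,(e^M-1)+r\,(1-\alpha)\,(e^{-M}-1)\Big\}\;,
\end{equation*}
through its Legendre transform in $M$:
\begin{equation*}
\mc I^{\rm R}(\rho,j)\;=\;\mc I^{\rm bulk}(\rho,j)\;+\;\av{\mf b^*_{\alpha,A}\big(\rho(0),j(0)\big)+\mf b^*_{\beta,B}\big(\rho(1),-j(1)\big)}\;.
\end{equation*}
Let $U(J)$ and $U^{\rm R}(J)$ be the infima of $\mc I^{\rm D}$ and $\mc I^{\rm R}$ over time-independent paths with $j\equiv J$. These are the predictions of the additivity principle. Set
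\begin{equation}\label{Lambda}
\Lambda(\lambda)\;=\;U^*(\lambda)\;=\;\sup_{J\in\bb R}\,\{\lambda J-U(J)\}\;.
\end{equation}

The definitions of $\mc I^{\rm D}$, $U$ and $\Lambda$ make sense for any continuous positive functions $D$, $\sigma$ on an open interval of densities containing $\alpha$ and $\beta$. The first one also extends to higher dimensions. Let $\mc O$ be a compact connected Riemannian manifold with smooth boundary, such as a smooth domain of $\bb R^d$ or $[0,1]\times\bb T^{d-1}$. Let $\Gamma_-$, $\Gamma_+$ be disjoint nonempty unions of components of $\partial\mc O$. A path on $\mc O$ is a periodic $C^1$ solution of $\partial_t\rho+\operatorname{div}j=0$ with $\rho=\alpha$ on $\Gamma_-$, $\rho=\beta$ on $\Gamma_+$, and $j$ tangent to the rest of the boundary. Its cost $\mc I^{\rm D}$ is the time average of $\int_{\mc O}|j+D(\rho)\nabla\rho|^2/4\sigma(\rho)$, and $\bar\jmath$ is its mean inward flux through $\Gamma_-$. Let $v$ be the harmonic function equal to $0$ on $\Gamma_-$ and to $1$ on $\Gamma_+$, with Neumann conditions elsewhere, and let $\cpc(\mc O)=\int_{\mc O}|\nabla v|^2$. In particular, $\cpc([0,1])=1$.

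\begin{theorem}\label{t1}
For all continuous positive $D$, $\sigma$, all $\mc O$ as above and all $\lambda\in\bb R$,
\begin{equation*}
\sup_{(\rho,j)}\big\{\lambda\,\bar\jmath-\mc I^{\rm D}(\rho,j)\big\}\;=\;\cpc(\mc O)\,\Lambda(\lambda)\;.
\end{equation*}
The supremum runs over all paths on $\mc O$, of any period. It does not change if restricted to time-independent paths.
\end{theorem}

Thus no time-dependent path does better than the best stationary profile. This applies, in particular, to the models examined in \cite{SDA}.

The proof rests on the following description of $\Lambda$. Let $\mathsf y$ be a primitive of $D/2\sigma$, that is, half the chemical potential. For exclusion processes we take $\mathsf y(r)=\frac12\log[r/(1-r)]$. Put
\begin{equation*}
s=\sigma\circ\mathsf y^{-1}\;,\qquad a=\mathsf y(\alpha)\;,\qquad b=\mathsf y(\beta)\;,\qquad\ell=\lambda+a-b\;.
\end{equation*}

\begin{proposition}\label{p1}
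Assume that the range of $\mathsf y$ is $\bb R$. Then $\Lambda$ is finite and
\begin{equation}\label{prod}
\Lambda(\lambda)\;=\;\sup_Y\ \Big(\int_0^1s(Y)\,dt\Big)\Big(\ell^2-\int_0^1\dot Y^2\,dt\Big)\;,
\end{equation}
where $Y$ runs over $C^1$ functions with $Y(0)=a$, $Y(1)=b$. Let $\dist$ be the distance on $\bb R^2$ given by the metric $s(y)^{-1}dx^2+dy^2$. Then, for all $m\ge0$,
\begin{equation}\label{dist}
\Lambda(\lambda)\le m\quad\text{if and only if}\quad|\ell|\le\dist\big((0,a),(\sqrt m,b)\big)\;.
\end{equation}
\end{proposition}

If $c\equiv1$, then $s(y)=(2\cosh y)^{-2}$ and the surface is the hyperbolic plane. Where $\Lambda\ge0$, \eqref{dist} becomes the formula of \cite{DDR},
$\sinh^2\sqrt\Lambda=\alpha(1-\beta)(e^\lambda-1)+\beta(1-\alpha)(e^{-\lambda}-1)$.

\subsection*{The additivity principle}

We return to the particle system, with $D$ and $\sigma$ given by \eqref{sigma}. The next two theorems are our main results.

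\begin{theorem}\label{t2}
Assume that $\theta<1$. For every rate $c$, all $\alpha,\beta,A,B$, and all $\lambda,J\in\bb R$,
\begin{equation*}
\lim_{N\to\infty}\Lambda_N(\lambda)\;=\;\Lambda(\lambda)\;,\qquad\lim_{N\to\infty}I_N(J)\;=\;U^{**}(J)\;.
\end{equation*}
\end{theorem}

\begin{theorem}\label{t3}
Assume that $\theta=1$ and $\alpha=\beta=A=B=1/2$. There exist a gradient rate $c$ and $\lambda\in\bb R$ such that
\begin{equation*}
\liminf_{N\to\infty}\Lambda_N(\lambda)\;>\;(U^{\rm R})^*(\lambda)\;,\qquad
\limsup_{N\to\infty}I_N(1)\;<\;(U^{\rm R})^{**}(1)\;.
\end{equation*}
\end{theorem}

\begin{remark}
If $c\equiv1$, the functional $\mc I^{\rm R}$ is convex and averaging in time does not increase it, so the example needs a nonconstant diffusivity. We do not identify the limit of $I_N$ in Theorem \ref{t3}, and we do not treat external fields in the bulk.
\end{remark}

Proposition \ref{p1} and Theorem \ref{t1} are proved in Section \ref{s3}. The path behind Theorem \ref{t3} is constructed in Section \ref{s4}. Section \ref{s5} deals with the particle system.

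\section{The rate functional in strong contact}\label{s3}

We start by rewriting the rate functionals in the variable $y=\mathsf y(\rho)$, for which $D(\rho)\,\partial_x\rho=2s(y)\,\partial_xy$. Expanding the square in $\mc I^{\rm bulk}$ gives the cross term
\begin{equation*}
\int_0^1j\,\partial_xy\,dx\;=\;j(1)\,y(1)-j(0)\,y(0)+\int_0^1\mathsf y(\rho)\,\partial_t\rho\,dx\;.
\end{equation*}
The last integral is a time derivative, so it has zero average. Hence, when $\mc I^{\rm D}$ is finite,
\begin{equation}\label{symD}
\lambda\bar\jmath-\mc I^{\rm D}(\rho,j)\;=\;\ell\,\bar\jmath-\av{\int_0^1\Big\{\frac{j^2}{4s(y)}+s(y)(\partial_xy)^2\Big\}dx}\;.
\end{equation}
Optimizing over $J$ in \eqref{Lambda}, we get
\begin{equation}\label{stat}
\Lambda(\lambda)\;=\;\sup_{y(0)=a,\ y(1)=b}\Big\{\ell^2\Big(\int_0^1\frac{dx}{s(y)}\Big)^{-1}-\int_0^1s(y)\,(y')^2\,dx\Big\}\;.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p1}]
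Given a $C^1$ profile $y$, let $R=\int_0^1dx/s(y)$. Change variables by $dt=dx/[R\,s(y)]$ and set $Y(t)=y(x)$. The map $y\mapsto Y$ is a bijection of the $C^1$ profiles from $a$ to $b$, and
\begin{equation*}
\int_0^1s(Y)\,dt=\frac1R\;,\qquad\int_0^1s(y)\,(y')^2\,dx=\frac1R\int_0^1\dot Y^2\,dt\;.
\end{equation*}
This turns \eqref{stat} into \eqref{prod}. The product in \eqref{prod} is negative unless $|Y-a|\le|\ell|$ everywhere, so $\Lambda$ is finite.

By \eqref{prod}, $\Lambda(\lambda)\le m$ if and only if
\begin{equation*}
\ell^2\;\le\;\inf_Y\Big\{\frac m{\int_0^1s(Y)\,dt}+\int_0^1\dot Y^2\,dt\Big\}\;=\;\inf_{X,Y}\int_0^1\Big\{\frac{\dot X^2}{s(Y)}+\dot Y^2\Big\}\,dt\;,
\end{equation*}
where $X$ runs over the $C^1$ functions from $0$ to $\sqrt m$. The identity is Schwarz's inequality, with equality for $\dot X$ proportional to $s(Y)$. The last infimum is the square of the distance.
\end{proof}

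The next lemma is the key step of the article. It involves only $s$, $a$, $b$ and $\lambda$, with $\Lambda$ given by \eqref{stat}.

\begin{lemma}\label{cal}
Let $s\colon\bb R\to(0,\infty)$ be continuous, and fix $\lambda\in\bb R$, $\delta>0$. There exist $\kappa\ge0$, $g\in C_c(\bb R)$ and $h\in C^\infty(\bb R^2)$ with the following properties. For some $R$, $h$ is constant on each of the half-planes $\{y\ge R\}$, $\{y\le-R\}$. Moreover,
\begin{equation*}
h(0,a)=-a-\lambda\;,\qquad h(1,b)=-b\;,\qquad\kappa+\int_a^bg(y)\,dy\;\le\;\Lambda(\lambda)+\delta\;,
\end{equation*}
and, for all $x,y,p,q\in\bb R$,
\begin{equation}\label{calin}
s(y)\,\Big\{\big[p\,\partial_xh(x,y)+q\,\partial_yh(x,y)\big]^2-q^2\Big\}\;\le\;\kappa\,p^2+g(y)\,p\,q\;.
\end{equation}
\end{lemma}

\begin{proof}
Since a constant may be added to $h$, the two prescribed values can be replaced by the condition $h(1,b)-h(0,a)=\ell$.

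\smallskip\noindent{\it Case 1: $|\ell|\ge|a-b|$.} An affine $Y$ in \eqref{prod} shows that $\Lambda(\lambda)\ge0$. Let $m=\Lambda(\lambda)+\delta$. As a function of $\ell$, $\Lambda$ is even, convex and finite, hence continuous. By \eqref{dist}, there is therefore $\ell'>|\ell|$ with $\dist((0,a),(\sqrt m,b))\ge\ell'$. Let
\begin{equation*}
h_0(x,y)\;=\;\min\big\{\ell'\,,\,\dist\big((0,a),(\sqrt m\,x,y)\big)\big\}\;.
\end{equation*}
A curve of length at most $\ell'$ issued from $(0,a)$ stays in the strip $|y-a|\le\ell'$, where the metric is comparable to the Euclidean one. Thus $h_0$ is Lipschitz and constant outside a compact set. Also $h_0(1,b)-h_0(0,a)=\ell'$ and, by the triangle inequality,
\begin{equation}\label{eik}
\frac{s(y)}m\,(\partial_xh_0)^2+(\partial_yh_0)^2\;\le\;1\quad\text{almost everywhere.}
\end{equation}

Let $h_\epsilon$ be a mollification of $h_0$ at scale $\epsilon$. By Jensen's inequality and the continuity of $s$, it satisfies \eqref{eik} everywhere with $1+o(1)$ on the right. Set $h=\ell\,h_\epsilon/[h_\epsilon(1,b)-h_\epsilon(0,a)]$. The prefactor tends to $\ell/\ell'$, which has modulus less than $1$, so $h$ satisfies \eqref{eik} for $\epsilon$ small. By Schwarz's inequality,
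\begin{equation*}
(p\,\partial_xh+q\,\partial_yh)^2\;\le\;\frac m{s(y)}\,p^2+q^2\;.
\end{equation*}
This is \eqref{calin} with $\kappa=m$ and $g=0$.

\smallskip\noindent{\it Case 2: $|\ell|<|a-b|$.} Let $\Delta$ be the interval with endpoints $a$, $b$. Choose $k\in\bb R$ such that $\int_a^bk\,(s+k^2)^{-1/2}dy=\ell$, and let
\begin{equation*}
Z=\int_\Delta\frac{dy}{\sqrt{s+k^2}}\;,\qquad M=\int_\Delta\frac{s\;dy}{\sqrt{s+k^2}}\;.
\end{equation*}
The monotone profile with $|\dot Y|=Z\sqrt{s(Y)+k^2}$ goes from $a$ to $b$ in unit time. It satisfies $\int s(Y)\,dt=M/Z$ and $\int\dot Y^2dt=ZM+\ell^2$. By \eqref{prod}, $\Lambda(\lambda)\ge-M^2$.

Take $h$ depending only on $y$, with $h'$ smooth and compactly supported, $|h'|\le1$, $\int_a^bh'=\ell$, and $h'$ uniformly close on $\Delta$ to $k\,(s+k^2)^{-1/2}$. Choose $f\in C_c(\bb R)$ with $0\le f\le[s\,(1-h'^2)]^{1/2}$, the second inequality being an equality on $\Delta$. Let $M_1=\int_a^bf$. If the approximation is good enough, $M_1^2\ge M^2-\delta$. The left-hand side of \eqref{calin} is at most
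\begin{equation*}
-f^2q^2\;\le\;M_1^2\,p^2-2M_1f\,p\,q\;.
\end{equation*}
With $\kappa=M_1^2$ and $g=-2M_1f$, we get $\kappa+\int_a^bg=-M_1^2\le\Lambda(\lambda)+\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
If $F\in C^1(\mc O)$ takes constant values $F_\pm$ on $\Gamma_\pm$, Green's formula gives
\begin{equation}\label{green}
\int_{\mc O}\nabla F\cdot\nabla v\;=\;(F_+-F_-)\,\cpc(\mc O)\;.
\end{equation}
In particular, $\int_{\mc O}f(v)\,|\nabla v|^2=\cpc(\mc O)\int_0^1f$ for every continuous $f$. Hence, if $(\rho,J)$ is a time-independent path on $[0,1]$ from $\alpha$ to $\beta$, then $(\rho\circ v,J\nabla v)$ is one on $\mc O$, with flux and cost multiplied by $\cpc(\mc O)$. This is the transformation of \cite{ABDS}. It shows that the supremum over time-independent paths is at least $\cpc(\mc O)\Lambda(\lambda)$.

For the converse, fix a path on $\mc O$ and let $y=\mathsf y(\rho)$. We may assume that $s$ is defined on all of $\bb R$. Indeed, let $\mf p$ be the projection onto the range of $y$, a compact interval containing $a$ and $b$, and replace $s$ by $s\circ\mf p$. The cost of the path is unchanged. The value of \eqref{stat} does not increase, because composing a profile with $\mf p$ preserves the first integral and does not increase the second, and Lipschitz profiles can be approximated in $H^1$ by $C^1$ ones.

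Let $h$ be given by Lemma \ref{cal} and set $H=h(v,y)$. The function $H+y$ equals $-\lambda$ on $\Gamma_-$ and $0$ on $\Gamma_+$. At each point of $\mc O$ it is a function of the density at that point, so $(H+y)\,\partial_t\rho$ has zero time average. By the continuity equation,
\begin{equation*}
\lambda\,\bar\jmath\;=\;\av{\int_{\mc O}j\cdot\nabla(H+y)}\;.
\end{equation*}
Maximize over $j$ pointwise, and then apply \eqref{calin} to each component in an orthonormal frame:
\begin{equation*}
j\cdot\nabla(H+y)-\frac{|j+2s(y)\nabla y|^2}{4s(y)}\;\le\;s(y)\big\{|\nabla H|^2-|\nabla y|^2\big\}\;\le\;\kappa\,|\nabla v|^2+g(y)\,\nabla y\cdot\nabla v\;.
\end{equation*}
By \eqref{green}, at every time the right-hand side has integral $\cpc(\mc O)\{\kappa+\int_a^bg\}$. Thus $\lambda\bar\jmath-\mc I^{\rm D}(\rho,j)\le\cpc(\mc O)\{\Lambda(\lambda)+\delta\}$, and $\delta$ is arbitrary.
\end{proof}

\section{The rate functional in weak contact}\label{s4}

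We first record the analogue of \eqref{symD}. Let $\Psi(q)=\sup_u\{qu-2(\cosh u-1)\}$, an even function with $0\le\Psi(q)\le q^2/4$. For $y=\mathsf y(r)$, set
\begin{equation*}
\gamma_-(y)=\frac{\sqrt{\chi(\alpha)\chi(r)}}A\;,\qquad
\mc B_-(y,q)=\gamma_-(y)\,\Psi\Big(\frac q{\gamma_-(y)}\Big)+2\gamma_-(y)\,[\cosh(y-a)-1]\;.
\end{equation*}
Define $\gamma_+$, $\mc B_+$ in the same way from $\beta$, $B$, $b$. As $\mf b_{\alpha,A}(r,M)=2\gamma_-(y)[\cosh(M+a-y)-\cosh(a-y)]$, we have $\mf b^*_{\alpha,A}(r,q)=q\,(y-a)+\mc B_-(y,q)$. The computation leading to \eqref{symD} now gives
\begin{equation}\label{symR}
\lambda\bar\jmath-\mc I^{\rm R}=\ell\,\bar\jmath-\av{\int_0^1\Big\{\frac{j^2}{4s(y)}+s(y)(\partial_xy)^2\Big\}dx+\mc B_-(y(0),j(0))+\mc B_+(y(1),j(1))}\,.
\end{equation}

\begin{proposition}\label{p2}
Let $\alpha=\beta=A=B=1/2$. There exist a gradient rate $c$ and a path with $\bar\jmath=1$ such that $\mc I^{\rm R}(\rho,j)<(U^{\rm R})^{**}(1)$.
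\end{proposition}

The path behaves like a relaxation oscillator. Two boundary layers have the same cost at current $1$, one being cheaper for larger currents and the other for smaller ones. The system alternates between them, while a nearby region stores and releases the excess mass. The rest of the bulk carries a constant current.

\begin{proof}
The functional $\mc I^{\rm R}$ is defined for any continuous $D\colon[0,1]\to(0,\infty)$, with $\sigma=\chi D$. We work in this class until the last step. Here $a=b=0$, $\chi=(2\cosh y)^{-2}$, and both boundary costs equal
\begin{equation*}
\mc B(y,q)\;=\;1+q\arsinh(q\cosh y)-\sqrt{q^2+\sech^2y}\;.
\end{equation*}

\smallskip\noindent{\it Step 1: The coefficients.} Let $s_0$ be the continuous function which is affine on $[2,3]$ and satisfies
\begin{equation*}
s_0(y)=\begin{cases}
\sech^2(1)\,\sech^2y&y\le1\;,\\
\sech^4y&1\le y\le2\;,\\
1&3\le y\le4\;,\\
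\cosh^2(4)\,\sech^2y&y\ge4\;.
\end{cases}
\end{equation*}
Then $0<s_0\le1$, with $s_0=1$ exactly on $[3,4]$. For $L>0$, the mobility $s=s_0/L$ corresponds to a continuous positive diffusivity on $[0,1]$. Let
\begin{equation*}
\zeta(y)=\Big|\int_y^3\sqrt{1-s_0}\;\Big|\;,\qquad F(y,q)=\mc B(y,q)+q\,\zeta(y)\;.
\end{equation*}
One computes $\partial_y\mc B(y,1)=\operatorname{sgn}(y)\,(1-\sech^4y)^{1/2}$. Since $s_0\le\sech^4$ on $[0,1]$ and $s_0\ge\sech^4$ on $[2,3]$, the function $F(\cdot,1)$ is nonincreasing on $(-\infty,1]$, constant on $[1,2]$ and nondecreasing on $[2,\infty)$. Denote its minimum by $F_*$. For $y\in[1,2]$,
\begin{equation*}
\partial_qF(y,1)\;=\;\arsinh(\cosh y)+\zeta(y)\;=\;F_*-1+\sqrt{1+\sech^2y}\;,
\end{equation*}
which is strictly decreasing in $y$. Hence, for some $c_*>0$,
\begin{equation}\label{kink}
\tfrac12\,\big\{F(2,1+\epsilon)+F(1,1-\epsilon)\big\}\;=\;F_*-c_*\,\epsilon+O(\epsilon^2)\;.
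\end{equation}

Take $s=s_0/L$ and $\lambda=L/2$. Stretch space and time by the factor $L$, which preserves the continuity equation. Then \eqref{symR} reads $\lambda\bar\jmath-\mc I^{\rm R}=L/4-\mc C_L$, where
\begin{equation*}
\mc C_L=\av{\int_0^L\Big\{\frac{(j-1)^2}4+\frac{j^2\,[1-s_0(y)]}{4s_0(y)}+s_0(y)(\partial_xy)^2\Big\}dx+\mc B(y(0),j(0))+\mc B(y(L),j(L))}\,.
\end{equation*}
All terms are nonnegative. Moreover,
\begin{equation}\label{amgm}
\frac{j^2\,(1-s_0)}{4s_0}+s_0\,(\partial_xy)^2\;\ge\;|j|\,\sqrt{1-s_0}\;|\partial_xy|\;,
\end{equation}
with equality if $|\partial_xy|=|j|\sqrt{1-s_0}/2s_0$.

\smallskip\noindent{\it Step 2: Time-independent paths.} We claim that $\mc C_L\ge2F_*-o(1)$ as $L\to\infty$, uniformly over time-independent paths. We may assume that $\mc C_L\le2F_*$. The first term then gives $|J-1|\le CL^{-1/2}$. The second gives a point $x_0$ with $1-s_0(y(x_0))\le C/L$, so that $\zeta(y(x_0))=o(1)$. The boundary terms confine $y(0)$ and $y(L)$ to a fixed compact set. Applying \eqref{amgm} on $[0,x_0]$ and on $[x_0,L]$,
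\begin{equation*}
\mc C_L\;\ge\;F(y(0),J)+F(y(L),J)-2J\,\zeta(y(x_0))\;\ge\;2F_*-o(1)\;.
\end{equation*}

\smallskip\noindent{\it Step 3: A periodic path.} We first work on the half-line $x\ge0$. For $0<\epsilon<1/2$, let $y^\pm$ solve
\begin{equation*}
(y^\pm)'=(1\pm\epsilon)\,\frac{\sqrt{1-s_0(y^\pm)}}{2s_0(y^\pm)}\;,\qquad y^+(0)=2\;,\quad y^-(0)=1\;,
\end{equation*}
until they reach $3$, and keep them equal to $3$ afterwards. As $1-s_0$ vanishes linearly at $3$, this happens before a point $R$ independent of $\epsilon$. The functions $y^\pm$ are $C^1$. Let $\rho^\pm$ be the corresponding densities.

Set $T=\epsilon^{-4/3}$ and $n=\epsilon^{-2/3}$. Let $\vartheta\colon\bb R\to[0,1]$ be smooth, with $\vartheta=1$ on $[1,T]$, $\vartheta(t+T)=1-\vartheta(t)$ and $|\vartheta'|\le2$. Let $M$ be the $2T$-periodic function with $M'=\epsilon(2\vartheta-1)$ and $\min M=0$, so that $M\le\epsilon T$. Fix a smooth probability density $\varphi$ supported in $(0,1)$, and define
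\begin{equation*}
\rho(t,x)=\vartheta(t)\rho^+(x)+[1-\vartheta(t)]\rho^-(x)+\frac{M(t)}n\,\varphi\Big(\frac{x-R}n\Big)\;,\qquad j(t,x)=1+\int_x^\infty\partial_t\rho\;.
\end{equation*}
This pair solves the continuity equation and has mean current $1$. We estimate its cost region by region.

For $x\ge R+n$, we have $(y,j)=(3,1)$ and the integrand of $\mc C_L$ vanishes. For $R\le x\le R+n$, the last term of $\rho$ lies in $[0,C\epsilon^{1/3}]$, so $s_0(y)=1$ when $\epsilon$ is small. There $|j-1|\le\epsilon$ and $|\partial_xy|\le C\epsilon T/n^2=C\epsilon$, so this region costs at most $Cn\epsilon^2=C\epsilon^{4/3}$.

Consider now $[0,R]$ together with the boundary term. For $t\in[1,T]$, we have $y=y^+$ and $j=1+\epsilon$, and by the equality case of \eqref{amgm} the cost is $F(2,1+\epsilon)+R\epsilon^2/4$. For $t\in[T+1,2T]$ it is $F(1,1-\epsilon)+R\epsilon^2/4$. During the remaining fraction $1/T$ of the period it is bounded uniformly in $\epsilon$. By \eqref{kink}, the total cost on the half-line is at most $F_*-c_*\epsilon+C\epsilon^{4/3}$. Fix $\epsilon$ so that this is less than $F_*$.

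For $L>2(R+n)$, use this pair on $[0,L/2]$ and the pair $(\rho,j)(-t,L-x)$ on $[L/2,L]$. The result is a path with $\bar\jmath=1$, for which $\mc C_L$ does not depend on $L$ and is less than $2F_*$. By Step 2, for $L$ large, $\lambda-\mc I^{\rm R}(\rho,j)>(U^{\rm R})^*(\lambda)$. Therefore $\mc I^{\rm R}(\rho,j)<(U^{\rm R})^{**}(1)$.

\smallskip\noindent{\it Step 4: The rates.} Fix such an $L$ and let $D$ be the corresponding diffusivity. By Lemma \ref{bern}, for each $\delta>0$ there is a gradient rate whose diffusivity lies between $e^{-\delta}D$ and $e^\delta D$. By \eqref{symR} with $a=b$, this changes the cost of every path, and hence $(U^{\rm R})^{**}$, by a factor in $[e^{-\delta},e^\delta]$. The strict inequality persists for $\delta$ small.
\end{proof}

\section{Proof of Theorems \ref{t2} and \ref{t3}}\label{s5}

In this section $\lambda$ is fixed, and constants $C$ do not depend on $N$.

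\subsection*{The correctors}

A \emph{circulation} is a family $z=(z_i)_{i\in\bb Z}$ of cylinder functions, all but finitely many equal to zero, such that
\begin{equation*}
z_i(\eta^{i,i+1})=-z_i(\eta)\;,\qquad\sum_iz_i\equiv0\;.
\end{equation*}
Set $\bar z=\sum_i\tau_{-i}z_i$. If a measure $\mu$ is invariant under the exchanges across the bonds with $z_i\neq0$, then, for every bounded $G$,
\begin{equation}\label{circ}
\sum_iE_\mu[z_i\,\nabla_iG]\;=\;-2\,E_\mu\Big[G\sum_iz_i\Big]\;=\;0\;.
\end{equation}
The next result is proved in Appendix \ref{app}.

\begin{lemma}\label{corr}
The function $\sigma$ is continuous on $[0,1]$ and positive on $(0,1)$. For every $\epsilon>0$, there exist a finite partition of $[0,1]$ into intervals $\Delta_p$, cylinder functions $f_p$ and circulations $z^p$ such that
\begin{align*}
\tfrac12\,\nu_r\big[c\,(w+\xi_{f_p})^2\big]&\;\le\;\sigma(r)+\epsilon&&\text{for }r\in\Delta_p\;,\\
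\tfrac12\,\nu_r\big[c^{-1}(w+\bar z^p)^2\big]&\;\le\;(1+\epsilon)\,\chi(r)^2/\sigma(r)&&\text{for }r\in\Delta_p\cap[\epsilon,1-\epsilon]\;.
\end{align*}
\end{lemma}

Given such a family, and a vector $\mb W=(W_0,(W_p)_{p\ge1})$ of real numbers, write
\begin{equation*}
\mc S(r,\mb W)=\frac12\,\nu_r\Big[c\,\Big(W_0w+\sum_pW_p\,\xi_{f_p}\Big)^2\Big]\;,\quad
\mc R(r,\mb W)=\frac12\,\nu_r\Big[\frac1c\Big(W_0w+\sum_pW_p\,\bar z^p\Big)^2\Big]\;.
\end{equation*}

\subsection*{The principal eigenvalue}

Let $\mf d_iG$ be the value of $G$ with $\eta_i$ set to $1$ minus its value with $\eta_i$ set to $0$. For $\psi\colon\Omega_N\to(0,\infty)$ with $\sum_\eta\psi(\eta)^2=1$ and $G\colon\Omega_N\to\bb R$, define
\begin{align*}
\bb D^{\rm bulk}(\psi)&=\frac N2\sum_{i=0}^{N-1}\sum_\eta c_i\,(\nabla_i\psi)^2\;,\\
\bb K^{\rm bulk}(\psi,G)&=N\sum_{i=0}^{N-1}\sum_\eta c_i\,\psi(\eta)\,\psi(\eta^{i,i+1})\,[\cosh(\nabla_iG)-1]\;,\\
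\bb D^-(\psi)&=\frac{N^{1-\theta}}A\sum_{\eta:\,\eta_0=0}\big[\sqrt\alpha\,\psi(\eta)-\sqrt{1-\alpha}\,\psi(\eta^0)\big]^2\;,\\
\bb K^-(\psi,G)&=\frac{2N^{1-\theta}\sqrt{\chi(\alpha)}}A\sum_{\eta:\,\eta_0=0}\psi(\eta)\,\psi(\eta^0)\,[\cosh(\mf d_0G+a+\lambda)-1]\;.
\end{align*}
The terms $\bb D^+$, $\bb K^+$ are obtained by replacing the site $0$ and $\alpha$, $A$, $a+\lambda$ by the site $N$ and $\beta$, $B$, $b$. Let $\bb D$ and $\bb K$ be the sums of the three corresponding terms, all of which are nonnegative.

Let $L_{N,\lambda}$ be the matrix $L_N$ with the off-diagonal entries for creation and removal at site $0$ multiplied by $e^\lambda$ and $e^{-\lambda}$. Its principal eigenvalue is $\Lambda_N(\lambda)/N$. Denote by $u$, $\hat u$ positive right and left eigenvectors with $\sum_\eta u\hat u=1$.

\begin{lemma}\label{mm}
{\rm(a)} For every $\psi$, $\Lambda_N(\lambda)=\bb K(\psi,\log(u/\psi))-\bb D(\psi)$.

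\noindent{\rm(b)} Let $\psi_N=\sqrt{u\hat u}$. For every $G$, $\Lambda_N(\lambda)\le\bb K(\psi_N,G)-\bb D(\psi_N)$.
\end{lemma}

\begin{proof}
Group each transition with its reverse. Since $c_i$ is invariant under the exchange, $\alpha=\sqrt{\chi(\alpha)}\,e^a$ and $1-\alpha=\sqrt{\chi(\alpha)}\,e^{-a}$, we get
\begin{equation*}
N\sum_\eta\psi\,e^{-G}\,L_{N,\lambda}(\psi\,e^G)\;=\;\bb K(\psi,G)-\bb D(\psi)\;.
\end{equation*}
This gives (a). For $\psi=\psi_N$, write $G=\log(u/\psi_N)+F$. The left-hand side becomes $N\sum_{\eta,\eta'}\hat u(\eta)L_{N,\lambda}(\eta,\eta')u(\eta')\,e^{F(\eta')-F(\eta)}$. Apply $e^x\ge1+x$ to the off-diagonal terms. The part linear in $F$ vanishes by the two eigenvalue equations, and (b) follows.
\end{proof}

Choose $G=\sum_iH(i/N)\,\eta_i$ in (b), with $H$ affine, $H(0)=-a-\lambda$ and $H(1)=-b$. Then $\bb K^\pm=0$ and $\nabla_iG=O(1/N)$. Hence, for all $\theta\le1$,
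\begin{equation}\label{apr}
\Lambda_N(\lambda)+\bb D(\psi_N)\;\le\;C\;.
\end{equation}

\subsection*{A replacement lemma}

Until the end of the proof of the upper bound, assume that $\theta<1$. We work along a subsequence on which $\Lambda_N(\lambda)$ converges to its upper limit, which we may suppose finite. By \eqref{apr}, $\bb D(\psi_N)\le C$.

Let $\mb E_N$ be the expectation under $\psi_N^2$. The empirical measure $\pi=N^{-1}\sum_i\eta_i\delta_{i/N}$ belongs to the compact space $\mc M$ of positive measures on $[0,1]$ with mass at most $2$. Passing to a further subsequence, its law converges to some $\mb P$, with expectation $\mb E$. The law $\mb P$ is concentrated on measures $\rho(x)dx$ with $0\le\rho\le1$, which we identify with their densities.

The exchange of the sites $i<k$ is a product of nearest-neighbour exchanges which uses each bond between them at most twice. By the triangle and Schwarz inequalities, $\sum_\eta[\psi_N(\eta^{i,k})-\psi_N(\eta)]^2\le C(k-i)/N$. Therefore,
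\begin{equation}\label{swap}
\big|\,\mb E_N[F(\eta^{i,k})-F(\eta)]\,\big|\;\le\;C\,\|F\|_\infty\sqrt{(k-i)/N}\;.
\end{equation}
This yields the following form of the one and two blocks estimates of \cite{GPV}.

\begin{lemma}\label{rep}
For every cylinder function $f$ and every continuous $W\colon[0,1]\times\mc M\to\bb R$,
\begin{equation*}
\lim_N\mb E_N\Big[\frac1N\sum_iW(i/N,\pi)\,\tau_if\Big]\;=\;\mb E\int_0^1W(x,\rho)\,\nu_{\rho(x)}[f]\,dx\;.
\end{equation*}
\end{lemma}

\begin{proof}
By linearity, let $f$ be a product of $k$ distinct occupation variables. Divide $[0,1]$ into $n$ equal intervals, and let $S$ be the set of sites corresponding to one of them. Put $X=|S|^{-1}\sum_{i\in S}\tau_if$ and $Y=(|S|^{-1}\sum_{i\in S}\eta_i)^k$. Up to $O(1/|S|)$, each of $X^2$, $XY$, $Y^2$ is an average of products of $2k$ distinct variables of $S$. Two such products differ by at most $2k$ exchanges within $S$. By \eqref{swap}, $\limsup_N\mb E_N[(X-Y)^2]\le Cn^{-1/2}$.

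Freeze the first argument of $W$ on each interval and replace $X$ by $Y$. Then let $N\to\infty$, and $n\to\infty$ using Lebesgue's differentiation theorem.
\end{proof}

Let $(e_k)_{k\ge1}$ be the orthonormal sine basis of $L^2([0,1])$. A \emph{test field} is a smooth function $W(x,\pi)$ of $x$ and of finitely many coordinates $\<\pi,e_k\>$. It is \emph{interior} if it vanishes for $x$ outside a compact subset of $(0,1)$. The coordinates determine $\rho$, so interior test fields are dense in $L^2(dx\otimes\mb P)$. A test field changes by $O(N^{-2})$ under a nearest-neighbour exchange. It does not change under a flip at $0$ or $N$, because $e_k(0)=e_k(1)=0$.

\subsection*{An energy estimate}

We need the energy estimate with its sharp constant.

\begin{proposition}\label{en}
$\mb P$-almost surely, $\rho\in H^1([0,1])$, $\rho(0)=\alpha$ and $\rho(1)=\beta$. Moreover, $\mb E\int_0^1(\rho')^2dx<\infty$ and
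\begin{equation*}
\liminf_N\,\bb D(\psi_N)\;\ge\;\mb E\int_0^1\mb 1\{0<\rho<1\}\,\frac{\sigma(\rho)\,(\rho')^2}{4\,\chi(\rho)^2}\,dx\;.
\end{equation*}
\end{proposition}

\begin{proof}
If $K_i(\eta^{i,i+1})=-K_i(\eta)$, then $\mb E_N[K_i]=-\frac12\sum_\eta K_i\,(\nabla_i\psi_N)\,[\psi_N(\eta)+\psi_N(\eta^{i,i+1})]$. By Young's inequality,
\begin{equation}\label{young}
\bb D^{\rm bulk}(\psi_N)\;\ge\;\mb E_N\Big[\sum_iK_i\Big]-\frac1{2N}\,\mb E_N\Big[\sum_i\frac{K_i^2}{c_i}\Big]\;.
\end{equation}
Fix $\epsilon$, a family as in Lemma \ref{corr}, and interior test fields $\mb W=(W_0,(W_p))$. Take
\begin{equation*}
K_i\;=\;W_0(i/N,\pi)\,\tau_iw+\sum_p\sum_kW_p(k/N,\pi)\,\tau_kz^p_{i-k}\;.
\end{equation*}
These functions are antisymmetric up to $O(N^{-2})$, so \eqref{young} holds up to $O(1/N)$. The circulations cancel in the sum over $i$, and a summation by parts gives $\sum_iK_i=\<\pi,\partial_xW_0\>+O(1/N)$. Also, $K_i=W_0\,\tau_iw+\sum_pW_p\,\tau_i\bar z^p+O(1/N)$, with all fields evaluated at $(i/N,\pi)$. By Lemma \ref{rep},
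\begin{equation}\label{en1}
\liminf_N\,\bb D(\psi_N)\;\ge\;\mb E\int_0^1\big\{\rho\,\partial_xW_0-\mc R(\rho(x),\mb W)\big\}\,dx\;.
\end{equation}

Taking $W_p=0$ for $p\ge1$ shows that $W_0\mapsto\mb E\int\rho\,\partial_xW_0$ is bounded on $L^2(dx\otimes\mb P)$. By Riesz's theorem, $\rho$ has almost surely a weak derivative $\rho'$, which belongs to this space. We may thus replace $\rho\,\partial_xW_0$ by $-\rho'W_0$ in \eqref{en1}, and extend the inequality to all fields in $L^2(dx\otimes\mb P)$. Choose
\begin{equation*}
W_0=-\frac{\sigma(\rho)\,\rho'}{2\chi(\rho)^2}\,\mb 1\{\epsilon\le\rho\le1-\epsilon\}\;,\qquad W_p=W_0\,\mb 1\{\rho(x)\in\Delta_p\}\;.
\end{equation*}
By Lemma \ref{corr}, the integrand is at least $(1-\epsilon)\,\sigma(\rho)(\rho')^2/4\chi(\rho)^2$ on $\{\epsilon\le\rho\le1-\epsilon\}$, and it vanishes elsewhere. Let $\epsilon\to0$.

It remains to identify the boundary values. Since $\theta<1$, by Schwarz's inequality,
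\begin{equation*}
\big|\mb E_N[(\eta_0-\alpha)(\eta_1-\alpha)]\big|\le\sum_{\eta:\,\eta_0=0}\big|(1-\alpha)\psi_N(\eta^0)^2-\alpha\,\psi_N(\eta)^2\big|\le C\big[N^{\theta-1}\bb D^-(\psi_N)\big]^{1/2}\to0\,.
\end{equation*}
By \eqref{swap}, $|\mb E_N[(\eta_i-\alpha)(\eta_k-\alpha)]|\le C\sqrt\epsilon+o(1)$ for distinct $i,k\le\epsilon N$. Averaging over $i$ and $k$ gives $\mb E[(\epsilon^{-1}\int_0^\epsilon\rho\,dx-\alpha)^2]\le C\sqrt\epsilon$. Hence $\rho(0)=\alpha$, and in the same way $\rho(1)=\beta$.
\end{proof}

\subsection*{Upper bound}

\begin{proposition}\label{up}
If $\theta<1$, then $\limsup_N\Lambda_N(\lambda)\le\Lambda(\lambda)$.
\end{proposition}

\begin{proof}
Let $h$, $\kappa$, $g$ be given by Lemma \ref{cal}. The function $\mf h(x,r)=h(x,\mathsf y(r))$ is constant for $r$ near $0$ and for $r$ near $1$. It therefore extends to a smooth function on $[0,1]\times\bb R$ with bounded derivatives. Let $\bar\rho$ be the affine profile from $\alpha$ to $\beta$, and $\bar H(x)=\mf h(x,\bar\rho(x))$. Let $\Pi_n=\sum_{k\le n}\<\,\cdot\,,e_k\>\,e_k$ and $\rho_n=\bar\rho+\Pi_n(\pi-\bar\rho)$. Define
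\begin{equation*}
\mc F_n(\pi)\;=\;\<\pi,\bar H\>+\int_0^1dx\int_{\bar\rho(x)}^{\rho_n(x)}\big[\mf h(x,r)-\bar H(x)\big]\,dr\;.
\end{equation*}
Its functional derivative is the test field $H_n=\bar H+\Pi_n[\mf h(\cdot,\rho_n)-\bar H]$.

Fix $\epsilon$, a family as in Lemma \ref{corr}, and interior test fields $W_p$, $p\ge1$. Put $W_0=\partial_xH_n$. Apply Lemma \ref{mm}(b) to
\begin{equation*}
G\;=\;N\,\mc F_n(\pi)+\frac1N\sum_p\sum_kW_p(k/N,\pi)\,\tau_kf_p\;.
\end{equation*}
For $N$ large, $\mf d_0G=\bar H(0)=-a-\lambda$ and $\mf d_NG=\bar H(1)=-b$, so $\bb K^\pm=0$. In the bulk,
\begin{equation*}
N\,\nabla_iG\;=\;W_0(i/N,\pi)\,\tau_iw+\sum_pW_p(i/N,\pi)\,\tau_i\xi_{f_p}+O(1/N)\;.
\end{equation*}
Bounding $\psi_N(\eta)\psi_N(\eta^{i,i+1})$ by the mean of the two squares gives
\begin{equation*}
\bb K(\psi_N,G)\;\le\;\frac1{2N}\sum_i\mb E_N\big[c_i\,(N\nabla_iG)^2\big]+o(1)\;.
\end{equation*}
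By Lemma \ref{rep}, the right-hand side converges to $\mb E\int\mc S(\rho(x),\mb W)\,dx$. Let $W_p$ approach $W_0\,\mb 1\{\rho(x)\in\Delta_p\}$ in $L^2(dx\otimes\mb P)$, and then let $\epsilon\to0$. We obtain
\begin{equation}\label{kin}
\limsup_N\,\big\{\Lambda_N(\lambda)+\bb D(\psi_N)\big\}\;\le\;\mb E\int_0^1\sigma(\rho)\,(\partial_xH_n)^2\,dx\;.
\end{equation}

By Proposition \ref{en}, $\rho-\bar\rho\in H^1_0$ almost surely. On $H_0^1$ the operators $\Pi_n$ are contractions which converge strongly to the identity. Hence $\rho_n\to\rho$ and $H_n\to H:=\mf h(\cdot,\rho(\cdot))$ in $H^1$, with $\|\partial_xH_n\|_2\le C(1+\|\rho'\|_2)$. By dominated convergence, \eqref{kin} holds with $H$ in place of $H_n$. Subtracting the bound of Proposition \ref{en},
\begin{equation*}
\lim_N\Lambda_N(\lambda)\;\le\;\mb E\int_0^1\mb 1\{0<\rho<1\}\;s(y)\,\big\{(H')^2-(y')^2\big\}\,dx\;,\qquad y=\mathsf y(\rho)\;.
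\end{equation*}
The function $\mf g(r)=\int_a^{\mathsf y(r)}g$ is $C^1$ on $[0,1]$ and constant near the endpoints. By \eqref{calin} with $p=1$, $q=y'$, and since $\kappa\ge0$, the integrand is at most $\kappa+(\mf g\circ\rho)'$. As $\rho(0)=\alpha$ and $\rho(1)=\beta$, the integral is at most $\kappa+\int_a^bg\le\Lambda(\lambda)+\delta$.
\end{proof}

\subsection*{Lower bound}

\begin{proposition}\label{low}
Let $\mc I=\mc I^{\rm D}$ if $\theta<1$ and $\mc I=\mc I^{\rm R}$ if $\theta=1$. For every path $(\rho,j)$,
\begin{equation*}
\liminf_N\Lambda_N(\lambda)\;\ge\;\lambda\,\bar\jmath-\mc I(\rho,j)\;.
\end{equation*}
\end{proposition}

\begin{proof}
Assume that $\mc I(\rho,j)<\infty$ and let $y=\mathsf y(\rho)$. Fix $\epsilon$ with $\epsilon\le\rho\le1-\epsilon$, and a family as in Lemma \ref{corr}. For $p\ge1$, let $W_p(t,x)$, $V_p(t,x)$ be smooth functions, with the same period as the path, which vanish near $x=0$ and $x=1$. Put $W_0=\partial_xy$ and $V_0=j/2\chi(\rho)$.

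Let $\mu_t$ be the product measure on $\Omega_N$ with densities $\rho_i=\rho(t,i/N)$. Denote by $E$ and $\|\cdot\|$ its expectation and $L^2$ norm. Define
\begin{equation*}
\phi_t=\frac1N\sum_p\sum_kW_p(t,k/N)\,\tau_kf_p\;,\qquad\psi_t=\frac{e^{\phi_t}\sqrt{\mu_t}}{Z_t}\;,\qquad G_t=\log\frac u{\psi_t}\;,
\end{equation*}
where $Z_t$ normalizes $\psi_t$. The function $\phi_t$ is bounded and has variance $O(1/N)$. Hence $\omega=\psi_t^2/\mu_t$ is bounded above and below, and $\|\omega-1\|\to0$. For $N$ large, $\omega$ does not depend on $\eta_0$, $\eta_N$. All estimates below are uniform in $t$, which we omit until the last step.

\smallskip\noindent{\it Step 1: The Dirichlet form.} We have $N\nabla_i\log\psi=W_0\,\tau_iw+\sum_pW_p\,\tau_i\xi_{f_p}+o(1)$, with the coefficients evaluated at $i/N$. Thus
\begin{equation}\label{dir}
\bb D^{\rm bulk}(\psi)=\int_0^1\mc S(\rho,\mb W)\,dx+o(1)\;,\quad
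\bb D^-(\psi)=2N^{1-\theta}\gamma_-(y(0))\,[\cosh(y(0)-a)-1]\;,
\end{equation}
and similarly for $\bb D^+$. The boundary terms vanish if $\theta<1$, so $\bb D(\psi)\le C$ in both regimes. By Lemma \ref{mm}(a) and \eqref{apr}, $\bb K(\psi,G)\le C$. Since $\cosh x-1\ge x^2/2$,
\begin{equation}\label{G1}
\sum_i\|\nabla_iG\|^2\le C/N\;,\qquad\|\mf d_0G\|\le C\;.
\end{equation}
In particular, $\sum_i\|\nabla_iG\|\le C$.

\smallskip\noindent{\it Step 2: Regularity of $G$.} We claim that
\begin{equation}\label{G2}
\max_i\|\mf d_iG\|\le C\;,\qquad\max_i\big|E[\mf d_i\mf d_{i+1}G]\big|\le CN^{-1/4}\;.
\end{equation}
Observe that $(\mf d_{i+1}G)(\eta^{i,i+1})=\mf d_i(G+\nabla_iG)(\eta)$, and that the exchange modifies $\mu$ by a factor $1+O(1/N)$. Hence $\|\mf d_{i+1}G\|\le(1+C/N)\|\mf d_iG\|+C\|\nabla_iG\|$. Iterating and using \eqref{G1} gives the first bound.

For the second, let $n_i=\rho_i(1-\rho_{i+1})+\rho_{i+1}(1-\rho_i)$. For every function $F$,
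\begin{equation}\label{ibp}
n_i^{-1}E[(\tau_iw)\,\nabla_iF]\;=\;E[\mf d_{i+1}F]-E[\mf d_iF]+(\rho_{i+1}-\rho_i)\,E[\mf d_i\mf d_{i+1}F]\;.
\end{equation}
It suffices to check this for $F=1$, $\eta_i$, $\eta_{i+1}$ and $\eta_i\eta_{i+1}$.

Fix $i\le N/2$. Let $F=\mf d_iG$ and $d_k=E[\mf d_kF]=E[F\,(\eta_k-\rho_k)]/\chi(\rho_k)$. By Bessel's inequality, $\sum_kd_k^2\le C\|F\|^2\le C$. So there is $k\in(i,i+\sqrt N]$ with $|d_k|\le CN^{-1/4}$. For $l>i$ we have $\nabla_lF=\mf d_i\nabla_lG$, and \eqref{ibp} gives $|d_{l+1}-d_l|\le C\|\nabla_lG\|+C/N$. Sum over $i<l<k$ and use Schwarz's inequality with \eqref{G1} to get $|d_{i+1}|\le CN^{-1/4}$. For $i>N/2$, take $F=\mf d_{i+1}G$ and move to the left instead. This proves \eqref{G2}.

\smallskip\noindent{\it Step 3: The bulk.} Let $m_i=E[\mf d_iG]$, which is bounded by \eqref{G2}, and let
\begin{equation*}
K_i\;=\;\frac{j(i/N)}{n_i}\,\tau_iw+\sum_p\sum_kV_p(k/N)\,\tau_kz^p_{i-k}\;.
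\end{equation*}
Since $\psi(\eta)\psi(\eta^{i,i+1})=[1+O(1/N)]\,\omega(\eta)\mu(\eta)$, by \eqref{G1} and Young's inequality,
\begin{equation*}
\bb K^{\rm bulk}(\psi,G)+o(1)\;\ge\;\frac N2\sum_iE\big[\omega\,c_i(\nabla_iG)^2\big]\;\ge\;\sum_iE[K_i\nabla_iG]-\frac1{2N}\sum_iE\Big[\frac{K_i^2}{\omega\,c_i}\Big]\;.
\end{equation*}
The subtracted term converges to $\int_0^1\mc R(\rho,\mb V)\,dx$.

Consider the contribution to $\sum_iE[K_i\nabla_iG]$ of the circulations placed at $k$. Making the density constant on a fixed window around $k$ changes $\mu$ by a factor $1+O(1/N)$. For the modified measure the contribution vanishes by \eqref{circ}. The circulations therefore contribute at most $CN^{-1}\sum_i\|\nabla_iG\|=O(1/N)$ in total.

By \eqref{ibp} and \eqref{G2}, the remaining part equals $\sum_ij(i/N)(m_{i+1}-m_i)+O(N^{-1/4})$. Sum by parts, and use $\partial_xj=-\partial_t\rho$ and $\sum_i(\partial_t\rho_i)\,m_i=\sum_\eta G\,\partial_t\mu$. We obtain
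\begin{equation}\label{Kb}
\bb K^{\rm bulk}(\psi,G)\;\ge\;j(1)\,m_N-j(0)\,m_0+\frac1N\sum_\eta G\,\partial_t\mu-\int_0^1\mc R(\rho,\mb V)\,dx-o(1)\;.
\end{equation}

\smallskip\noindent{\it Step 4: The boundary.} Let $\gamma^N_-=N^{1-\theta}\gamma_-(y(0))\,\omega$ and $\gamma^N_+=N^{1-\theta}\gamma_+(y(1))\,\omega$. Then $\bb K^-=E[\,2\gamma^N_-\{\cosh(\mf d_0G+a+\lambda)-1\}]$, and similarly for $\bb K^+$. By the definition of $\Psi$,
\begin{equation}\label{Kpm}
\begin{aligned}
\bb K^-(\psi,G)&\;\ge\;j(0)\,(m_0+a+\lambda)-E\big[\gamma_-^N\,\Psi(j(0)/\gamma_-^N)\big]\;,\\
\bb K^+(\psi,G)&\;\ge\;-j(1)\,(m_N+b)-E\big[\gamma_+^N\,\Psi(j(1)/\gamma_+^N)\big]\;.
\end{aligned}
\end{equation}
If $\theta<1$, the expectations tend to $0$ because $\Psi(q)\le q^2/4$. If $\theta=1$, their sums with $\bb D^-(\psi)$ and $\bb D^+(\psi)$ converge to $\mc B_-(y(0),j(0))$ and $\mc B_+(y(1),j(1))$.

\smallskip\noindent{\it Step 5: Averaging in time.} Insert \eqref{dir}, \eqref{Kb} and \eqref{Kpm} in Lemma \ref{mm}(a). The terms in $m_0$ and $m_N$ cancel. Recall that $G_t=\log u-\frac12\log\mu_t-\phi_t+\log Z_t$. When summed against $\partial_t\mu_t$, the first two terms give time derivatives and the last gives $0$. Hence
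\begin{equation*}
\av{\sum_\eta G\,\partial_t\mu}\;=\;\av{E[\partial_t\phi]}\;=\;O(1)\;.
\end{equation*}
Averaging over a period, we get
\begin{equation*}
\liminf_N\Lambda_N(\lambda)\;\ge\;\ell\,\bar\jmath-\av{\int_0^1\big\{\mc R(\rho,\mb V)+\mc S(\rho,\mb W)\big\}\,dx+\mb 1\{\theta=1\}\,(\mc B_-+\mc B_+)}\;.
\end{equation*}
Let $W_p$ and $V_p$ approach $W_0\mb 1\{\rho\in\Delta_p\}$ and $V_0\mb 1\{\rho\in\Delta_p\}$ in $L^2(dt\,dx)$, and then let $\epsilon\to0$. By Lemma \ref{corr}, the integrand may be replaced by $j^2/4s(y)+s(y)(\partial_xy)^2$. The proposition follows from \eqref{symD} and \eqref{symR}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t2} and \ref{t3}]
The functions $\Lambda_N$ are convex and vanish at $0$. By \eqref{apr} they are bounded above at each point, so they are locally Lipschitz, uniformly in $N$. Fix $J$ and apply Proposition \ref{low} to time-independent paths with currents $J\pm1$. This gives $\lambda_0>0$ such that, for $N$ large, the concave function $\lambda J-\Lambda_N(\lambda)$ is negative at $\pm\lambda_0$. The same holds for any larger $\lambda_0$, and thus
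\begin{equation}\label{leg}
I_N(J)\;=\;\max_{|\lambda|\le\lambda_0}\{\lambda J-\Lambda_N(\lambda)\}\;.
\end{equation}

Assume that $\theta<1$. Proposition \ref{low}, applied to time-independent paths, and Proposition \ref{up} show that $\Lambda_N\to\Lambda$. The convergence is locally uniform, so by \eqref{leg} $I_N(J)\to\Lambda^*(J)=U^{**}(J)$. This proves Theorem \ref{t2}.

Assume that $\theta=1$, and take the rate and the path of Proposition \ref{p2}. By Proposition \ref{low}, $\liminf_N\Lambda_N(\lambda)\ge\lambda-\mc I^{\rm R}(\rho,j)$ for all $\lambda$. Since $\mc I^{\rm R}(\rho,j)<(U^{\rm R})^{**}(1)$, the right-hand side exceeds $(U^{\rm R})^*(\lambda)$ for some $\lambda$. By \eqref{leg} and equicontinuity, $\limsup_NI_N(1)\le\mc I^{\rm R}(\rho,j)$. This proves Theorem \ref{t3}.
\end{proof}

\appendix
\section{The mobility}\label{app}

We collect here the facts about \eqref{sigma} used above. Fix $0<r<1$, and let $\mc A$ be the space of $\xi\in L^2(\nu_r)$ with $\xi(\eta^{0,1})=-\xi(\eta)$. An element $\xi\in\mc A$ is \emph{closed} if, for almost every $\eta$, $\sum_{k<n}(\tau_{i_k}\xi)(\eta^{(k)})=0$ along every loop $\eta=\eta^{(0)},\dots,\eta^{(n)}=\eta$ with $\eta^{(k+1)}=(\eta^{(k)})^{i_k,i_k+1}$. We rely on the characterization of closed forms, due to Varadhan \cite{V93} and proved for Bernoulli measures in \cite[Section 4]{FUY}; see also \cite[Appendix 3]{KL}.

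\begin{theorem}[\cite{FUY}]\label{closed}
Every closed element of $\mc A$ belongs to the closure in $L^2(\nu_r)$ of the linear span of $w$ and of the functions $\xi_f$, $f$ a cylinder function.
\end{theorem}

It implies a formula dual to \eqref{sigma}. A Thomson principle of this type appears in \cite{Sh}; we include a proof of the version we need.

\begin{lemma}\label{thom}
For $0<r<1$, $\chi(r)^2/\sigma(r)=\frac12\inf_z\nu_r[c^{-1}(w+\bar z)^2]$, where $z$ runs over all circulations.
\end{lemma}

\begin{proof}
For $n$ large, $\nu_r[w\,\xi_f]=-2\,\nu_r[f\,(\eta_{-n}-\eta_{n+1})]=0$. Applying \eqref{circ} to $G=\sum_{|k|\le n}k\,\eta_k$ and to $G=\sum_{|k|\le n}\tau_kf$ gives $\nu_r[\bar z\,w]=\nu_r[\bar z\,\xi_f]=0$. Thus $\nu_r[(w+\bar z)(w+\xi_f)]=2\chi$. By Schwarz's inequality, $\sigma>0$ and $\chi^2/\sigma$ is at most the right-hand side.

We claim that any $\xi\in\mc A$ orthogonal to all $\bar z$ is closed. Take a loop $(\eta^{(k)})$ of configurations on a finite interval $S$, and a cylinder function $g$ of the sites outside $S$. Then
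\begin{equation*}
z_i\;=\;g\sum_{k:\,i_k=i}\big(\mb 1\{\eta|_S=\eta^{(k)}\}-\mb 1\{\eta|_S=\eta^{(k+1)}\}\big)
\end{equation*}
is a circulation. The relation $\nu_r[\xi\bar z]=0$ says that the sum of $\xi$ along the loop, as a function of the sites outside $S$, is orthogonal to $g$. The claim follows.

Let $\xi_*$ minimize $\nu_r[c\,\xi^2]$ over the closure of $\{w+\xi_f\}$. Then $\nu_r[c\,\xi_*\xi_f]=0$ and $\nu_r[c\,\xi_*w]=2\sigma$. Hence $\xi'=(\chi/\sigma)\,c\,\xi_*-w$ is orthogonal to $w$ and to all $\xi_f$. By Theorem \ref{closed} it is orthogonal to all closed elements, and by the claim it lies in the closure of the vector space $\{\bar z\}$. Finally, $\frac12\nu_r[c^{-1}(w+\xi')^2]=\chi^2/\sigma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{corr}]
Both $\sigma$ and $\chi^2/\sigma$ are infima of polynomials in $r$, hence upper semicontinuous. Therefore $\sigma$ is continuous on $(0,1)$. It is continuous at the endpoints because $0\le\sigma\le\chi\max c$. A function or a circulation which is almost optimal at one density remains so nearby, and the partition is obtained by compactness.
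\end{proof}

The last result uses gradient models with Bernstein polynomials as diffusivities, a construction due to Nahum \cite{N}.

\begin{lemma}\label{bern}
Every continuous $d\colon[0,1]\to(0,\infty)$ is a uniform limit of diffusivities of gradient rates.
\end{lemma}

\begin{proof}
For $n\ge1$, let
\begin{equation*}
c(\eta)\;=\;\frac1{n+1}\sum_{k=0}^nd\Big(\frac1n\sum_{-k\le i\le n+1-k,\ i\neq0,1}\eta_i\Big)\;.
\end{equation*}
In the product $(n+1)\,c\,w$, translate the $k$-th term by $k$, which changes it by a gradient. With $S=\eta_0+\dots+\eta_{n+1}$, the sum becomes
\begin{equation*}
\sum_{k=0}^n(\eta_k-\eta_{k+1})\,d\Big(\frac{S-1}n\Big)\;=\;(\eta_0-\eta_{n+1})\,d\Big(\frac{S-1}n\Big)\;=\;F(S-\eta_{n+1})-F(S-\eta_0)\;,
\end{equation*}
where $F(m+1)-F(m)=d(m/n)$, and the first two expressions are read as $0$ if $S\in\{0,n+2\}$. The last expression is a gradient, so $cw=g-\tau_1g$ for some $g$.

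Consequently, $\nu_r[c\,w\,\xi_f]=-2\,\nu_r[f\,(\tau_{-m}g-\tau_{m+1}g)]=0$ for $m$ large, and $f=0$ is optimal in \eqref{sigma}. Hence $D(r)=\nu_r[c]$. This is the $n$-th Bernstein polynomial of $d$, which converges uniformly to $d$.
\end{proof}

\end{document}
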